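# Exact Superdiffusive Asymptotics on the Three-Dimensional Randomly Oriented Manhattan Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every axis-parallel line of $\mathbb Z^3$ is given a direction by a fair coin, and a random walk follows the resulting one-way streets. Its mean square displacement was conjectured to have order $t\sqrt{\log t}$, and was known to lie between $t\log\log t$ and $t\log t$ in the sense of Laplace transforms. We prove the conjecture in real time, identify the constant, and establish an annealed central limit theorem. The excess displacement arises because each bit is reused along a whole line. Centering the time spent on a line isolates this coherent effect, and a variance contraction inequality, uniform in the chaos order, controls what remains.

**MSC2020 subject classifications:** Primary 60K37; secondary 60F05, 82C41.

## 1 Introduction and main results

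We determine how far a random walk travels in a three-dimensional city of random one-way streets. Whenever the walk returns to a street, it is pushed the same way as before. Streets have codimension two, so the number of returns diverges logarithmically. Faster spreading in turn makes returns rarer. Balancing the two effects suggests a mean square displacement of order $t\sqrt{\log t}$.

This balance treats the time spent on a street as deterministic. That time is a nonlinear function of all the directions, with an infinite chaos expansion, and it is correlated with the displacement. The difficulty is to show that this correlation is negligible.

Our argument resembles the scheme that Cheng and Chen (2026) use for one-bit covariance estimation. They center a statistic to remove the coherent term created by reused bits. They then bound the remainder uniformly in the chaos order, by cancelling a creation–annihilation factor against the number operator. Here the coherent term produces the answer, and the centered remainder is the error.

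### 1.1 Notation

Integrals over $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ use normalized Haar measure, and $|p|$ is the distance from $p$ to $0$. We write $\|\cdot\|_r$ for the $L^r$ norm of a random variable and $\|\cdot\|=\|\cdot\|_2$. The constants $c,C>0$ are absolute. We fix a smooth radial cutoff $0\le\vartheta\le1$, equal to $1$ on $\{|p|\le1\}$ and to $0$ on $\{|p|\ge2\}$.

The Laplace parameter $\lambda>0$ is always sufficiently small. Set
$$
\Lambda=\tfrac12\log\tfrac1\lambda,\qquad \eta=(\log\Lambda)^{-1/2},\qquad \varepsilon=e^{-\Lambda^{1/40}},\qquad \bar t=t+3,\qquad \rho_t=\bar t^{1/2}\log^3\bar t .
$$

### 1.2 Model and main results

Let $(\omega_\ell)$ be independent uniform signs indexed by the axis-parallel lines of $\mathbb Z^3$, and put $\omega_j(x)=\omega_{x+\mathbb Ze_j}$. The walk $X_t$ starts at $0$. For each $j=1,2,3$, it jumps from $x$ to $x+\omega_j(x)e_j$ at rate one. The symbols $\mathbb P$ and $\mathbb E$ average over both the walk and the environment.

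**Theorem 1.1.** As $t\to\infty$,
$$
\mathbb E|X_t|^2\sim 3\sqrt{2/\pi}\;t\sqrt{\log t},
\qquad
\frac{X_t}{t^{1/2}(\log t)^{1/4}}\Longrightarrow \mathcal N\big(0,\sqrt{2/\pi}\,I_3\big).
$$
The expected time spent on the line $\mathbb Ze_1$ before time $t$ is asymptotic to $\sqrt{\log t/(2\pi)}$. Moreover, as $\lambda\downarrow0$,
$$
\int_0^\infty e^{-\lambda t}\,\mathbb E|X_t|^2\,dt=(1+O(\eta))\,3\sqrt{2/\pi}\;\lambda^{-2}\sqrt{\log(1/\lambda)} .\tag{1.1}
$$

The number of jumps by time $t$ differs from $3t$ by $O(\sqrt t)$ in $L^2$. The discrete-time walk therefore has mean square displacement asymptotic to $\sqrt{2/\pi}\,n\sqrt{\log n}$ after $n$ steps.

### 1.3 Relation to existing work

The model goes back to Redner (1989) and Bouchaud et al. (1990). The closest rigorous work is by Ledger, Tóth and Valkó (2018). They showed that the walk is diffusive in dimensions four and higher. In dimension three they bounded the left side of (1.1) between $c\lambda^{-2}\log\log(1/\lambda)$ and $C\lambda^{-2}\log(1/\lambda)$, and conjectured the order $t\sqrt{\log t}$. We know of no later improvement of these two bounds.

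For a diffusion in the curl of the planar Gaussian free field, the analogous bounds are due to Tóth and Valkó (2012). The exponent was found by Cannizzaro, Haunschmid-Sibitz and Toninelli (2022), and the exact order by Chatzigeorgiou et al. (2025). Armstrong, Bou-Rabee and Kuusi (2024) obtained the constant and a quenched invariance principle, for drifts built from independent layers of finite range. The Manhattan drift has no such decomposition, since it is perfectly correlated along lines. Related critical limit theorems include those of Cannizzaro, Klose and Moulard (2026) and Moulard (2026).

The theorem of Cheng and Chen concerns Gaussian vectors. We borrow its number-operator cancellation to formulate Theorem 4.1, an elementary inequality for independent signs. Deriving a self-consistent equation by integration by parts is standard for random matrices (Khorunzhy, Khoruzhenko and Pastur, 1996). Proposition 4.3 inserts a first-chaos test function, of the kind behind the $\log\log$ bounds above, into Tartar's method of oscillating test functions. The annealed gradient estimate follows Delmotte and Deuschel (2005).

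### 1.4 Organization of the paper

Section 2 introduces the resolvent. Section 3 separates the coherent term from the centered remainder, and Section 4 bounds the remainder. Section 5 states and solves the resulting equation. Section 6 describes what is left open. The proofs are in the supplement.

## 2 Stationary fields and the resolvent

Let $T_yf(x)=f(x+y)$ and $\nabla_j=(T_{e_j}-T_{-e_j})/2$. The generator is
$$
G=-S+A,\qquad S=\sum_j\Big(1-\frac{T_{e_j}+T_{-e_j}}2\Big),\qquad A=\sum_j\omega_j\nabla_j .
$$
The symbol of $S$ is $s(p)=\sum_j(1-\cos p_j)\asymp|p|^2$. Since $\omega_j$ commutes with $\nabla_j$, the adjoint $G^*=-S-A$ is the generator in the environment $-\omega$. The transition kernel $p_t(x,y)$ is therefore doubly stochastic. It follows that the environment seen from the walk is stationary and that $X$ has stationary increments. Write $R=(\lambda-G)^{-1}$.

Let $(\tau_x\omega)_\ell=\omega_{\ell+x}$. By the spectral theorem, $F\circ\tau_x=e^{iQ\cdot x}F$ on $L^2$, with a spectral variable $Q\in\mathbb T^3$. For $q\in\mathbb T^3$, let $\mathcal H_q$ be the space of square integrable fields of the form $f(x)=e^{iq\cdot x}f(0)\circ\tau_x$, with $\langle f,h\rangle=\mathbb E f(0)\overline{h(0)}$. We identify $f$ with $f(0)$. Then $T_y=e^{iP\cdot y}$ on $\mathcal H_q$, where $P=q+Q$. On this space $S=s(P)$, and $A$ is bounded and skew-adjoint.

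Put
$$
\mathsf e_q(x)=e^{iq\cdot x},\qquad v_q=R\,\mathsf e_q,\qquad v_q^*=R^*\mathsf e_q,\qquad
g(q)=\mathbb Ev_q(0)=\int_0^\infty e^{-\lambda t}\,\mathbb Ee^{iq\cdot X_t}dt .
$$
Note that $|v_q|\le1/\lambda$. Since $-\omega$ has the law of $\omega$, the function $g$ is real, and estimates for $v_q$ also hold for $v_q^*$. Testing $(\lambda-G)v_q=\mathsf e_q$ against $v_q$ gives
$$
\lambda\|v_q\|^2+\langle Sv_q,v_q\rangle=g(q),\qquad\text{and hence}\qquad c\lambda\le g(q)\le\frac1{\lambda+s(q)} .\tag{2.1}
$$
The lower bound uses $1\le C\|v_q\|$. The upper bound follows by projecting onto the eigenvector $\mathsf e_q$ of $S$.

For $q\ne0$, define the effective diffusivity $D(q)\ge c$ by $1/g(q)=\lambda+|q|^2D(q)$. The centered energy is
$$
\mathcal E(q):=\lambda\|v_q-g(q)\mathsf e_q\|^2+\langle Sv_q,v_q\rangle=g(q)-\lambda g(q)^2=g(q)^2|q|^2D(q).\tag{2.2}
$$

We need heat kernel bounds that are accurate up to logarithms.

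**Lemma 2.1.** For $r\ge\rho_t$, we have $\mathbb P(\sup_{u\le t}|X_u|\ge r)\le Cr^{-100}$. Moreover, let $\ell$ be any line and let $\mathrm d$ be a nearest-neighbor difference in either argument of $p_t$. Then
$$
\sum_{z\in\ell}\|p_t(z,0)\|_4\le C\rho_t\bar t^{-3/2},\qquad
\sum_{z\in\ell}\|\mathrm dp_t(z,0)\|\le C\rho_t\bar t^{-2},\qquad
\sum_{z\in\ell}\|\mathrm dp_t(z,0)\|_4\le C\rho_t\bar t^{-7/4}.
$$

## 3 The obstruction: one bit reused along a line

Let $\ell_j=\mathbb Ze_j$, and write $F^{(\ell)}$ for $F$ evaluated with $\omega_\ell$ reversed. Define
$$
\gamma_j=\sum_{z\in\ell_j}e^{iq\cdot z}R(z,0),\qquad \Gamma(a)=\int_{\mathbb T^2}g(a,k)\,dk .
$$
Thus $\gamma_j$ is a weighted time spent on $\ell_j$ by the reversed walk. Fourier inversion gives $\gamma_1=\int_{\mathbb T^2}v^*_{(q_1,k)}(0)\,dk$. By symmetry, $\mathbb E\gamma_j=\Gamma(q_j)$ for each $j$.

**Proposition 3.1 (Coherent term and centered remainder).** For $q\neq0$,
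$$
g(q)\Big\{s(q)+\sum_j\Gamma(q_j)\sin^2q_j-|q|^2D(q)\Big\}=i\sum_j\mathcal R_j\sin q_j,
$$
where
$$
\mathcal R_j=\mathbb E\Big[\nabla_jv_q(0)\,\overline{\big(\gamma_j^{(\ell_j)}-\mathbb E\gamma_j\big)}\Big].
$$

Since $\|\nabla_jv_q\|\le C\sqrt{\mathcal E(q)}$, the right side is negligible if the fluctuations of $\gamma_j$ act with size $o(\sqrt\Gamma)$. A law of large numbers would give only $o(\Gamma)$.

## 4 A contraction theorem for centered line statistics

Expand $F\in L^2$ in the Walsh basis $\omega_J=\prod_{\ell\in J}\omega_\ell$. The annihilation operators are $\partial_\ell\omega_J=\mathbf 1_{\ell\in J}\,\omega_{J\setminus\ell}$, and the number operator is $N\omega_J=|J|\omega_J$. Set
$$
a_\ell(F)=\|\partial_\ell N^{-1/2}(F-\mathbb EF)\|\le\tfrac12\|F-F^{(\ell)}\| .
$$
The numbers $a_\ell(F)^2$ are known in sensitivity analysis as Shapley effects.

**Theorem 4.1 (Variance contraction).** For every $F\in L^2$, we have $\sum_\ell a_\ell(F)^2=\operatorname{Var}F$. For every summable $\theta:\mathbb Z^3\to\mathbb C$,
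$$
\operatorname{Var}\Big(\sum_x\theta(x)F\circ\tau_x\Big)\le\Big(\sum_\ell a_\ell(F)\Big)^2\sum_\ell\Big(\sum_{x\in\ell}|\theta(x)|\Big)^2 .
$$

No factor depends on the chaos order, so the theorem applies to the heat kernel itself.

**Corollary 4.2.** Let $F=\sum_z\alpha(z)p_t(z,0)$ with deterministic $|\alpha|\le2$. For every ball $B\subset\mathbb T^3$ of radius $r$,
$$
\|\mathbf 1_B(Q)(F-\mathbb EF)\|\le Cr\big(\rho_t\|F\|+\rho_t^{-40}\big).
$$

A second application, to centered products of two bits, shows that slow modes carry a vanishing fraction of the energy.

**Proposition 4.3 (Slow modes).** For $|q|\le\varepsilon$,
$$
\big\||P|\,\mathbf 1_{\{|P|\le\varepsilon\}}v_q\big\|^2\le C\eta^2\mathcal E(q)+\lambda^{20}.
$$

Corollary 4.2 confines the interaction in $\mathcal R_j$ to windows of $O(\log\Lambda)$ dyadic scales, at a cost of $\eta^{-1}$. Proposition 4.3 gains a factor $\eta$ on each of the two factors in $\mathcal R_j$.

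**Proposition 4.4 (Centered remainder).** For $\lambda^2\le|q|\le\varepsilon^2$,
$$
|\mathcal R_j|\le C\sqrt{\mathcal E(q)}\,\Big(\eta\sqrt{\Gamma(q_j)}+\Lambda^{1/10}\Big).
$$

## 5 The self-consistent equation and its solution

For $x\ge0$, let $\Phi(x)=\int_{|k|\ge e^{-x}}g(0,k)\,dk$, where $k\in\mathbb T^2$.

**Theorem 5.1.** Let $\lambda^2\le|q|\le\varepsilon^2$ and $x=\min\{\log(1/|q|),\Lambda\}$. Then
$$
\big|\sqrt{D(q)}-\sqrt{\Phi(x)}\big|\le C\big(\eta\sqrt{\Phi(x)}+\Lambda^{1/10}\big).
$$

This makes $\Phi$ an approximate solution of $\Phi'=1/(2\pi\Phi)$.

**Corollary 5.2.** Uniformly for $\lambda^2\le|q|\le\sqrt\lambda$, both $D(q)$ and $\Gamma(0)$ equal $(1+O(\eta))\sqrt{\Lambda/\pi}$.

Theorem 1.1 follows by Laplace inversion.

## 6 Discussion

The limit theorem is annealed and concerns a single time. We do not prove a quenched theorem or convergence in path space, and we do not expect the error in (1.1) to be sharp. The argument needs the a priori bounds of Lemma 2.1 to be correct up to logarithms. It therefore does not reach the conjectured order $t^{4/3}$ in dimension two.

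# Supplementary Material

**Proof order and standard tools.** Sections S1–S3 prove the heat kernel bounds, the exact identity and the contraction theorem. Sections S4 and S5 bound the remainder, and Section S6 concludes. We use three classical inequalities, the last two for $p\ge2$:

- Nash: $\|f\|_{\ell^2}^{10/3}\le C\langle Sf,f\rangle_{\ell^2}\|f\|_{\ell^1}^{4/3}$ on $\mathbb Z^3$.
- Burkholder: $\|M_t\|_p\le Cp\,\|[M]_t^{1/2}\|_p$ for martingales started at $0$.
- Bonami: $\|F\|_p\le(p-1)^{n/2}\|F\|$ for Walsh series of degree at most $n$.

## S1 Proof of the heat kernel bounds

**Displacement.** Let $\zeta_u=\tau_{X_u}\omega$ and $\mu=1/\bar t$. Put $f=(\mu+S)^{-1}\omega_j\in\mathcal H_0$, which is bounded and linear in $\omega$. The spectral measure of $\omega_j$ is uniform on $\{Q_j=0\}$. Hence $\|\mu f\|^2\le C\mu$, and $\|f\circ\tau_e-f\|^2\le C\log\bar t$ for $|e|=1$.

The time reversal of the stationary process $\zeta$ has generator $G^*$. Adding the forward and backward Dynkin formulas on $[0,u]$, for $u\le t$, gives the Lyons–Zheng decomposition
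$$
2\int_0^uSf(\zeta_{u'})\,du'=M_u+M_u^* .
$$
Each martingale jumps at the times of a Poisson clock of rate $3$. Given the clock, each jump has $L^p$ norm at most $C\sqrt{p\log\bar t}$, by stationarity of the jump chain and Bonami's inequality. The number of jumps has $L^{p/2}$ norm at most $Cp\bar t$. Burkholder's inequality therefore bounds both martingales in $L^p$ by $Cp^2\sqrt{\bar t\log\bar t}$.

The same bound holds for $\int_0^u\mu f(\zeta_{u'})\,du'$ and for the martingale $X_u\cdot e_j-\int_0^u\omega_j(X_{u'})\,du'$. Thus
$$
\|X_u\|_p\le Cp^2\sqrt{\bar t\log\bar t}\qquad(u\le t).
$$
For large $r\ge\rho_t$, we have $\sqrt{\bar t\log\bar t}\le r(\log r)^{-5/2}$. Taking $p=200\log r$ gives $\mathbb P(|X_u|\ge r/2)\le r^{-200}$. Now take a union bound over the at most $r^2$ integer times, and use Poisson tails between them. This proves the first assertion. In particular,
$$
\|p_t(z,0)\|_4\le\mathbb P(X_t=-z)^{1/4}\le C|z|^{-25}\qquad(|z|\ge\rho_t).\tag{S1}
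$$

**Pointwise bounds.** Nash's argument, applied to $G$ and $G^*$, gives $p_t(x,y)\le C\bar t^{-3/2}$ in every environment. For $t\ge1$ and $u\in[t/4,t/2]$, the semigroup property and Cauchy–Schwarz give
$$
|p_t(x+e,y)-p_t(x,y)|^2\le Ct^{-3/2}\sum_z|p_u(x+e,z)-p_u(x,z)|^2 .
$$
By stationarity, the expectation of the last sum equals
$$
\mathbb E\sum_z|p_u(z+e,0)-p_u(z,0)|^2\le-\frac d{du}\mathbb E\sum_zp_u(z,0)^2 .
$$
Averaging over $u$ yields $\|\mathrm dp_t(x,y)\|\le C\bar t^{-2}$. Differences in $y$ are handled by passing to $-\omega$, and the case $t\le1$ is trivial. Interpolation with the uniform bound gives $\|\mathrm dp_t(x,y)\|_4\le C\bar t^{-7/4}$.

To finish, sum these bounds over the $O(\rho_t)$ points of $\ell$ with $|z|\le\rho_t+1$, and use (S1) elsewhere. ∎

## S2 Proof of the exact identity

Write $v=v_q$. Take expectations in $(\lambda-G)v=\mathsf e_q$ at the origin. Since $\omega_j$ is constant along $\ell_j$,
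$$
(\lambda+s(q))g(q)-i\sum_j\sin q_j\;\mathbb E[\omega_{\ell_j}v(0)]=1 .\tag{S2}
$$
Fix $\ell=\ell_j$. We have $G-G^{(\ell)}=2\omega_\ell\mathbf 1_\ell\nabla_j$, so the resolvent identity gives $v-v^{(\ell)}=2\omega_\ell R^{(\ell)}(\mathbf 1_\ell\nabla_jv)$. Hence
$$
\mathbb E[\omega_\ell v(0)]=\tfrac12\mathbb E\big[\omega_\ell(v-v^{(\ell)})(0)\big]=\sum_{z\in\ell}\mathbb E\big[R^{(\ell)}(0,z)\nabla_jv(z)\big].
$$
Translations along $\ell$ commute with reversing $\omega_\ell$. Translating each term by $-z$, the sum becomes
$$
\mathbb E\big[\overline{\gamma_j^{(\ell)}}\,\nabla_jv(0)\big]=i\,\Gamma(q_j)\,g(q)\sin q_j+\mathcal R_j .
$$
Substitute this into (S2) and use $1=g(q)(\lambda+|q|^2D(q))$. ∎

## S3 Proof of the contraction theorem

**Proof of Theorem 4.1.** Put $U_\ell F=\partial_\ell N^{-1/2}(F-\mathbb EF)$. On the $n$th chaos, $\sum_\ell\partial_\ell^*\partial_\ell$ is multiplication by $n$, and the two factors $N^{-1/2}$ cancel it. Thus $\sum_\ell\|U_\ell F\|^2=\operatorname{Var}F$.

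Apply this identity to $\sum_x\theta(x)F\circ\tau_x$. Since $U_\ell(F\circ\tau_x)=(U_{\ell-x}F)\circ\tau_x$, its variance is at most
$$
\sum_\ell\Big(\sum_x|\theta(x)|\,a_{\ell-x}(F)\Big)^2 .
$$
The lines of one direction form a copy of $\mathbb Z^2$. On it, the inner sum is the convolution of $a(F)$ with the line sums of $|\theta|$. Young's inequality completes the proof. ∎

**Proof of Corollary 4.2.** Let $p$ be the center of $B$, let $n=\lceil1/(4r)\rceil$, and put $\theta(x)=n^{-3}e^{-ip\cdot x}\mathbf 1_{[0,n)^3}(x)$. Then $|\sum_x\theta(x)e^{iQ\cdot x}|\ge1/2$ on $B$, so Theorem 4.1 gives
$$
\|\mathbf 1_B(Q)(F-\mathbb EF)\|\le Cr\sum_\ell a_\ell(F).
$$
The $O(\rho_t^2)$ lines within distance $\rho_t$ of the origin contribute at most $C\rho_t\|F\|$ to the sum, by Cauchy–Schwarz.

For the other lines, note that $F$ is the quenched expectation of $\alpha(X_t)$ in the environment $-\omega$. Reversing $\omega_\ell$ has no effect until the walk reaches $\ell$. Lemma 2.1 therefore gives $a_\ell(F)\le C\operatorname{dist}(0,\ell)^{-50}$, and these terms sum to at most $C\rho_t^{-40}$. ∎

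## S4 Proof of the slow-mode estimate

Let $\|F\|_W$ be the sum of the absolute values of the Walsh coefficients of $F$. This norm is submultiplicative and translation invariant.

**Lemma S4.1.** Let $\xi\in\mathcal H_0$ have degree at most two and $\|\xi\|_W\le\varepsilon^{-1/4}$. Let $f\in\mathcal H_q$ have spectrum in $\{|P|\le2\varepsilon\}$ and satisfy $|f|\le\lambda^{-2}$. Then
$$
\|\xi f\|\le C(1+\|\xi\|)\|f\|+\lambda^{30}.
$$

*Proof.* We have $f=\vartheta(P/2\varepsilon)f=\sum_y\phi(y)T_yf$, where $|\phi(y)|\le C\varepsilon^3(1+\varepsilon|y|)^{-5}$. By Cauchy–Schwarz and stationarity,
$$
\|\xi f\|^2\le C\,\mathbb E\big[Z|f(0)|^2\big],\qquad Z=\sum_y|\phi(y)|\,|\xi(-y)|^2 .
$$
Here $\mathbb EZ\le C\|\xi\|^2$. The variable $|\xi(0)|^2$ has degree at most four, so $\sum_\ell a_\ell(|\xi(0)|^2)\le2\|\xi\|_W^2$. Theorem 4.1 then gives $\|Z-\mathbb EZ\|\le C\varepsilon^{1/2}$. By Bonami's inequality,
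$$
\mathbb E|Z-\mathbb EZ|^\Lambda\le(C\Lambda^2\varepsilon^{1/2})^\Lambda\le\lambda^{100}.
$$
The lemma follows from $Z\le\mathbb EZ+1+|Z-\mathbb EZ|^\Lambda$. ∎

**The centered pair statistic.** Let $\delta=\exp(-\Lambda^{1/80})$. Every fixed power of $1/\delta$ is at most $\varepsilon^{-1/4}$ for small $\lambda$. Define a real even function $\kappa$ on $\mathbb Z^2$ by
$$
\hat\kappa(k)=\frac{\vartheta(4k)-\vartheta(k/\delta)}{|k|^2\log(1/|k|)} .
$$
Then
$$
\kappa_0:=\kappa(0)\asymp\log\Lambda,\qquad \int|k|^2\log\tfrac1{|k|}\,\hat\kappa^2\,dk\le\kappa_0,\qquad \|\kappa\|_{\ell^2}\le C\delta^{-1},\qquad\|\kappa\|_{\ell^1}\le\delta^{-C}.
$$
Put
$$
\chi_j(x)=\sum_{y\perp e_j}\kappa(y)\,\omega_j(x+y),\qquad \xi_{ij}=\omega_i\chi_j-\kappa_0\mathbf 1_{i=j},\qquad \xi_j=(\xi_{ij})_{i\le3}.
$$
Let $b(P)=(\sin P_i)_{i\le3}$, and define the symmetric matrix multiplier
$$
m(P)=\frac{\delta^2I+bb^\top}{\delta^2+|b|^2}=\sum_y\check m(y)T_y .
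$$
It satisfies $mb=b$. By smoothness, $\sum_y(1+|y|)|\check m(y)|\le\delta^{-C}$. We claim that
$$
\|m(P)\xi_j\|^2\le C\kappa_0 .\tag{S3}
$$

For $i\ne j$, the fields $\omega_i$ and $\chi_j$ are independent. The spectral measure of $\xi_{ij}$ is therefore the convolution of $\hat\kappa^2dk$ on $\{k_j=0\}$ with the uniform measure on $\{P_i=0\}$. Given $k$, we have $P_i=k_i$, and the other two coordinates of $P$ are uniform.

The field $\xi_{jj}$ has spectrum in $\{P_j=0\}$. For finitely supported $\alpha$ on $\mathbb Z^2$, the sum $\sum_x\alpha(x)\xi_{jj}(x)$ is a quadratic form in independent signs with zero diagonal. Its second moment is at most twice the squared Frobenius norm, hence at most $2\|\alpha\|_{\ell^2}^2\|\kappa\|_{\ell^2}^2$. So $\xi_{jj}$ has spectral density at most $2\|\kappa\|_{\ell^2}^2$ on that plane.

These two descriptions give
$$
\Big\|\frac{\delta^2\xi_j}{\delta^2+|b|^2}\Big\|^2\le C\delta^2\|\kappa\|_{\ell^2}^2\le C.
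$$
Since $b_j\xi_{jj}=0$, they also give
$$
\Big\|\frac{b\,(b\cdot\xi_j)}{\delta^2+|b|^2}\Big\|^2
\le C\sum_{i\ne j}\iint\frac{\hat\kappa(k)^2\sin^2k_i\;dp\,dk}{\sin^2k_i+\sin^2p_1+\sin^2p_2}
\le C\sum_{i\ne j}\int\hat\kappa^2k_i^2\log\frac2{|k_i|}\,dk\le C\kappa_0 .
$$
This proves (S3).

**Proof of Proposition 4.3.** Write $v=v_q$ and $\mathcal E=\mathcal E(q)$, and set
$$
h_j=\vartheta(P/\varepsilon)\nabla_jv,\qquad H^2=\sum_j\|h_j\|^2,\qquad w=\sum_j\chi_jh_j .
$$
It suffices to bound $H^2$. We have $|h_j|\le C/\lambda$ and $\|(T_y-1)h_j\|\le2\varepsilon|y|H$. Lemma S4.1 applies to every product below.

The $Q$-spectrum of $\chi_j$ lies in $\{|Q|\ge\delta\}$, and that of $h_j$ lies in $\{|Q|\le3\varepsilon\}$. Hence $\langle\mathsf e_q,w\rangle=0$. Testing the resolvent equation against $w$ gives
$$
\langle Av,w\rangle=\lambda\langle v-g(q)\mathsf e_q,w\rangle+\langle Sv,w\rangle .
$$
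The lemma gives $\|w\|\le C\delta^{-1}H+\lambda^{25}$. For $|e|=1$, we use
$$
(T_e-1)(\chi_jh_j)=((T_e-1)\chi_j)\,T_eh_j+\chi_j\,(T_e-1)h_j
$$
together with $\|(T_e-1)\chi_j\|^2\le C\kappa_0$. The lemma then gives $\|S^{1/2}w\|\le C\sqrt{\kappa_0}H+\lambda^{25}$. Since $\sqrt\lambda\le\delta$, we obtain
$$
|\langle Av,w\rangle|\le C\sqrt{\mathcal E}\,\big(\sqrt{\kappa_0}H+\lambda^{25}\big).\tag{S4}
$$

On the other hand, center $\omega_i\chi_j$ and use $m(P)\nabla v=\nabla v$. This gives
$$
\langle Av,w\rangle=\kappa_0\sum_j\langle\nabla_jv,h_j\rangle+\sum_j\big\langle\nabla v,\,m(P)(\xi_jh_j)\big\rangle .
$$
The first term is real and at least $\kappa_0H^2$, because $\vartheta\ge\vartheta^2$. For the second, write
$$
m(P)(\xi_jh_j)=(m(P)\xi_j)\,h_j+\sum_y\check m(y)\,(T_y\xi_j)\,(T_y-1)h_j .
$$
By (S3) and the lemma, its norm is at most $C\sqrt{\kappa_0}H+\delta^{-C}\varepsilon H+\lambda^{25}$. Comparing with (S4),
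$$
\kappa_0H^2\le C\sqrt{\mathcal E}\,\big(\sqrt{\kappa_0}H+\lambda^{25}\big).
$$
Since $\kappa_0\asymp\eta^{-2}$ and $\mathcal E\le1/\lambda$, the proposition follows. ∎

## S5 Proof of the remainder bound

Take $j=1$, and write $a=q_1$, $\ell=\ell_1$, $\gamma=\gamma_1$, $v=v_q$ and $\mathcal E=\mathcal E(q)$. By (2.1) and (2.2), $\mathcal E\ge c\lambda^6$ and $\Gamma(a)\ge c\lambda$. These bounds absorb the terms $\lambda^{20}$ coming from Proposition 4.3.

**Step 1: undoing the reversal.** Let $u_t(z)=\sum_{y\in\ell}e^{iay_1}p_t(y,z)$. The resolvent identity for $G^*$ gives
$$
\gamma-\gamma^{(\ell)}=-2\omega_\ell\int_0^\infty\!\!\int_0^\infty e^{-\lambda(t+t')}\sum_{z\in\ell}p^{(\ell)}_{t'}(z,0)\,\nabla_1u_t(z)\,dt\,dt' .
$$
Summation by parts lets us place $\nabla_1$ on the kernel with the larger time. By Hölder's inequality and the $L^4$ bounds in Lemma 2.1, the inner sum has $L^2$ norm at most
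$$
C\rho_t\rho_{t'}(\bar t\,\bar t')^{-3/2}\max(\bar t,\bar t')^{-1/4}\le C\rho_t\bar t^{-13/8}\,\rho_{t'}\bar t'^{-13/8}.
$$
This is integrable, so $\|\gamma-\gamma^{(\ell)}\|\le C$. Up to an error $C\sqrt{\mathcal E}$, it remains to bound $\langle\nabla_1v,\gamma-\mathbb E\gamma\rangle$.

**Step 2: thickening the line.** Let $\lambda^3\le r\le4\varepsilon^2$ and $K=r\Lambda^9$. Write $z=(z_1,z')$, and define
$$
\gamma^K=\int\vartheta(k/K)\,v^*_{(a,k)}(0)\,dk=\sum_ze^{iaz_1}\theta_K(z')R(z,0),
\qquad \theta_K(z')=\int\vartheta(k/K)e^{ik\cdot z'}dk .
$$
We have $|\theta_K|\le1$, $\sum\theta_K=1$ and $\sum|\theta_K(z')|(1+K|z'|)\le C$. Thus $\gamma-\gamma^K=\int_0^\infty e^{-\lambda t}F_t\,dt$, where
$$
F_t=\sum_{z'}\theta_K(z')\sum_{z_1}e^{iaz_1}\big\{p_t((z_1,0),0)-p_t((z_1,z'),0)\big\}.\tag{S5}
$$
Apply Lemma 2.1 either directly or after telescoping across parallel lines. This gives
$$
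\|F_t\|\le C\beta_t,\qquad \beta_t=\rho_t\,\bar t^{-3/2}\min\{1,K^{-1}\bar t^{-1/2}\}.
$$
Splitting the integral at $K^{-2}$ and $r^{-2}$ shows that
$$
\int_0^\infty\min\{1,r\rho_t\}\,\beta_t\,dt\le C\frac rK\log^7\frac1r\le C\Lambda^{-2}.\tag{S6}
$$
Note that $\rho_t\beta_t\ge\rho_t^{-40}$. For every ball $B$ of radius $r$, Corollary 4.2 and (S6) now give
$$
\big\|\mathbf 1_B(Q)\big(\gamma-\gamma^K-\mathbb E(\gamma-\gamma^K)\big)\big\|\le C\Lambda^{-2}.\tag{S7}
$$

**Step 3: extreme frequencies.** Let $r_n=2^n\lambda^3$, and choose $n_*=O(\Lambda)$ with $2\varepsilon^2\le r_{n_*}<4\varepsilon^2$. With $P=q+Q$, decompose the mean-zero subspace of $L^2$ by the following spectral projections:

- $\Pi_0$ onto $\{|P|\le r_0\}$;
- $\Pi_n$ onto $\{r_{n-1}<|P|\le r_n\}$, for $1\le n\le n_*$;
- $\Pi_\infty$ onto $\{|P|>r_{n_*}\}$.

We have $\|\Pi_0\nabla_1v\|\le\lambda^{5/2}\sqrt{\mathcal E}$ and $|\gamma|\le1/\lambda$. So $\Pi_0$ contributes at most $\sqrt{\mathcal E}$.

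On the range of $\Pi_\infty$ we have $|Q|\ge\varepsilon^2$. Hence $\|\Pi_\infty F\|\le C\varepsilon^{-2}\max_{|e|=1}\|F\circ\tau_e-F\|$ for every $F$. Applying this to $u_t(0)$ and using Lemma 2.1,
$$
\|\Pi_\infty\gamma\|\le C\int_0^\infty\rho_t\,\bar t^{-3/2}\min\{1,\varepsilon^{-2}\bar t^{-1/2}\}\,dt\le C\log^4(1/\varepsilon)=C\Lambda^{1/10}.
$$
So $\Pi_\infty$ contributes at most $C\Lambda^{1/10}\sqrt{\mathcal E}$.

**Step 4: intermediate frequencies.** For $1\le n\le n_*$, put $K_n=r_n\Lambda^9$. By (S7), replacing each $\Pi_n\gamma$ with $\Pi_n\gamma^{K_n}$ costs at most $C\sqrt{\mathcal E}$ in total.

Let $P^k=(a,k)+Q$ be the momentum variable of $\mathcal H_{(a,k)}$. Its first coordinate is $P_1$. Whenever $r_{n-1}<|P|\le r_n$, with the convention $0/0=0$,
$$
\int_{|k|\le2K_n}\frac{\sin^2P_1}{|P^k|^2}\,dk\le CP_1^2\log\Big(1+\frac{4K_n^2}{P_1^2}\Big)\le C|P|^2\log\Lambda .
$$
The last inequality holds because $y\mapsto y\log(1+4K_n^2/y)$ is increasing. Now insert $|P^k|^{-1}|P^k|$ into the inner product and apply Cauchy–Schwarz:
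$$
|\langle\nabla_1v,\Pi_n\gamma^{K_n}\rangle|\le C\eta^{-1}\big\|\Pi_n|P|v\big\|\Big(\int_{|k|\le2K_n}\big\|\Pi_n|P^k|v^*_{(a,k)}\big\|^2dk\Big)^{1/2}.
$$
Throughout this integral, $|(a,k)|\le\varepsilon$. Also $|P^k|\le|P|+|k|+|q|\le\varepsilon$ on the range of $\Pi_n$.

Sum over $n$ by Cauchy–Schwarz and orthogonality. Then apply Proposition 4.3 to both factors, using $\mathcal E(a,k)\le g(a,k)$ for the second. The sum is at most
$$
C\eta^{-1}\cdot\eta\sqrt{\mathcal E}\cdot\eta\Big(\int g(a,k)\,dk\Big)^{1/2}=C\eta\sqrt{\mathcal E\,\Gamma(a)} .
$$
This proves Proposition 4.4. ∎

## S6 Proof of the main asymptotics

By (2.1), $\Phi(0)\le C$ and $0\le\Phi'\le C$.

**Lemma S6.1.** Let $|a|\le\varepsilon^2$ and $r=\max\{|a|,\sqrt\lambda\}$. Then $\Gamma(a)=\Phi(\log(1/r))+O(\log\Lambda)$.

*Proof.* Use Step 2 of Section S5 with $K=r\Lambda^9$. By (2.1), $0\le\mathbb E\gamma^K\le C\log\Lambda$.

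In (S5), we have $|e^{iaz_1}-1|\le\min\{2,r\rho_t\}$ when $|z_1|\le\rho_t$. For larger $|z_1|$, this factor is at most $|z_1|\min\{2,r\rho_t\}$, and (S1) applies. Replacing $a$ by $0$ therefore changes $\mathbb EF_t$ by at most $C\min\{1,r\rho_t\}\beta_t$. By (S6),
$$
\mathbb E(\gamma-\gamma^K)=\int(1-\vartheta(k/K))\,g(0,k)\,dk+O(1).
$$
By (2.1), this integral equals $\Phi(\log(1/r))+O(\log\Lambda)$. ∎

**Proof of Theorem 5.1.** For $q_j\ne0$, the lemma and the bound on $\Phi'$ give $\Gamma(q_j)=\Phi(x)+O(\log\Lambda+\log(|q|/|q_j|))$. Hence
$$
\bar\Gamma:=|q|^{-2}\sum_j\Gamma(q_j)\sin^2q_j=\Phi(x)+O(\log\Lambda).
$$
Insert Proposition 4.4 and (2.2) into Proposition 3.1, and divide by $g(q)|q|^2$. This gives
$$
|D(q)-\bar\Gamma|\le C+C\sqrt{D(q)}\,\big(\eta\sqrt{\bar\Gamma}+\Lambda^{1/10}\big).
$$
Replace $\bar\Gamma$ by $\Phi(x)+O(\log\Lambda)$, and divide by $\sqrt{D(q)}+\sqrt{\Phi(x)}\ge c$. ∎

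**Proof of Corollary 5.2.** In polar coordinates,
$$
2\pi\,\Phi'(x)=\text{average over }|k|=e^{-x}\text{ of }\frac1{\lambda e^{2x}+D(0,k)} .
$$
For $x\le\Lambda$ we have $\lambda e^{2x}\le1$. Theorem 5.1 applies on $[x_1,\Lambda]$, where $x_1=2\Lambda^{1/40}$. At the left endpoint, $\Phi(x_1)\le Cx_1<\Lambda^{1/4}$.

As long as $\Phi\le\Lambda^{1/4}$, the theorem gives $D\le C\Lambda^{1/4}$, and so $\Phi'\ge c\Lambda^{-1/4}$. Hence $\Phi(x_2)=\Lambda^{1/4}$ for some $x_2\le C\Lambda^{1/2}$.

On $[x_2,\Lambda]$, the theorem gives $D=(1+O(\eta))\Phi$, so that $(\Phi^2)'=(1+O(\eta))/\pi$. Therefore $\Phi(\Lambda)^2=(1+O(\eta))\Lambda/\pi$. Theorem 5.1 and Lemma S6.1 now give the two claims. ∎

**Proof of Theorem 1.1.** Take $q=\lambda^2e_1$. Since $\mathbb E|X_t|^4\le C\bar t^4$, Taylor's formula gives
$$
1-\lambda g(q)=\frac{\lambda^5}2\int_0^\infty e^{-\lambda t}\,\mathbb E(X_t\cdot e_1)^2dt+O(\lambda^4).
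$$
By Corollary 5.2, the left side equals $(1+O(\eta))\lambda^3\sqrt{\Lambda/\pi}$. Summing over the three coordinates proves (1.1).

Let $V(t)=\mathbb E|X_t|^2$. Stationarity of increments gives $V(t)\le2V(u)+2V(t-u)$. Averaging over $u\in[0,t]$ and using (1.1) with $\lambda=1/t$, we get
$$
V(t)\le C\bar t\sqrt{\log\bar t}.\tag{S8}
$$
Let $\sigma_T=T^{1/2}(\log T)^{1/4}$, fix $y\in\mathbb R^3\setminus\{0\}$, and put
$$
f_T(t)=\sigma_T^{-2}V(tT),\qquad \psi_T(t)=\mathbb E\exp(iy\cdot X_{tT}/\sigma_T).
$$
The increments of $\sqrt{f_T}$ and of $\psi_T/|y|$ between $t$ and $t'$ are at most $\sqrt{f_T(|t-t'|)}$. By (S8), both families are asymptotically equicontinuous as $T\to\infty$, and $f_T(t)\le C(1+t)^2$.

For each fixed $\mu>0$, apply (1.1) and Corollary 5.2 with $\lambda=\mu/T$ and $q=y/\sigma_T$. They give
$$
\int_0^\infty e^{-\mu t}f_T(t)\,dt\to\frac{\sqrt{2/\pi}}{\mu^2},
\qquad
\int_0^\infty e^{-\mu t}\psi_T(t)\,dt=\frac{g(q)}T\to\frac1{\mu+|y|^2/\sqrt{2\pi}} .
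$$
The Arzelà–Ascoli theorem and uniqueness of Laplace transforms yield, locally uniformly in $t$,
$$
f_T(t)\to\sqrt{2/\pi}\,t,\qquad \psi_T(t)\to\exp\big(-t|y|^2/\sqrt{2\pi}\big).
$$
At $t=1$ these are the variance asymptotics and the central limit theorem.

Finally, $\Gamma(0)=\int_0^\infty e^{-\lambda t}\,\mathbb P(X_t\in\mathbb Ze_1)\,dt$. The assertion on the time spent on a line follows from Corollary 5.2 and Karamata's Tauberian theorem. ∎
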